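\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\setlist[enumerate]{label=\textnormal{(\roman*)}}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\scal}{\mathrm R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\WW}{\mathcal W}
\newcommand{\PP}{\mathcal P}
\newcommand{\UU}{\mathcal U}
\newcommand{\ff}{\mathsf f}
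\newcommand{\xx}{\langle x\rangle}
\newcommand{\dd}{\,\mathrm d}

\title{Optimal convergence at cylindrical singularities in Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast, and on how large a region, a closed Ricci flow approaches a tangent flow $\R^k\times S^{n-k}$. In one fixed gauge, the modified flow at rescaled time $s$ is asymptotic to an explicit warped product on $\{|x|\le K\sqrt s\}$ for every $K$. On compact sets, its distance from the cylinder is either of exact order $1/s$ or exponentially small. No symmetry or curvature assumption is made. We also prove the Lojasiewicz inequality for the pointed $\WW$-entropy with the optimal exponent $3/4$, and we show that nondegenerate cylindrical singularities are isolated and of Type I.
\end{abstract}

\tableofcontents

\section{Introduction}

A solution of Hamilton's Ricci flow $\partial_tG=-2\Ric(G)$ on a closed manifold often becomes singular in finite time. A singularity is described to first order by its tangent flows, which are possibly singular Ricci shrinkers by the work of Bamler \cite{Bam}. Round cylinders are the models for the formation of necks. This paper asks how accurately such a model describes the flow.

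Throughout, $(M^n,G(t))_{t\in[-T,0)}$ is a closed Ricci flow with first singular time $0$, and $z$ is a point in the time-zero slice of its completion in the sense of Fang--Li \cite{FLa,FL}. The point $z$ carries a conjugate heat kernel measure $\mathrm d\nu_{z;t}=(4\pi|t|)^{-n/2}e^{-f_z}\dd V_{G(t)}$ and a pointed entropy $\WW_z(\tau)$. Fix $1\le k\le n-2$, put $m=n-k$, and let
\[
(\bar M,\bar g,\bar f)=\Big(\R^k\times S^m,\ g_E+g_S,\ \frac{|x|^2}4+\frac m2+\Theta\Big),
\]
where $\Ric(g_S)=g_S/2$ and $\Theta$ is the entropy of the cylinder. We call $z$ a \textbf{cylindrical singularity} if one of its tangent flows is generated by this shrinker. All tangent flows at $z$ then agree, as a consequence of the rigidity theorems of Li--Wang \cite{LW}, Colding--Minicozzi \cite{CM} and Li--Zhang \cite{LZ}.

Let $\xi_t$ be the flow of $-\na f_z$. The \textbf{modified Ricci flow} at $z$ is
\[
g(s):=e^s\xi_t^*G(t),\qquad f(s):=\xi_t^*f_z(t),\qquad t=-e^{-s}.
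\]
Write $[\,\cdot\,]_l$ for the sum of the pointwise norms of the derivatives of order at most $l$. Fang--Li \cite[Theorem 1.2]{FL} proved \textbf{strong uniqueness}: there is a time-independent embedding $\psi:\bar M\to M$ with
\begin{equation}\label{eq:FL}
[\psi^*g(s)-\bar g]_{[1/\ep]}+[\psi^*f(s)-\bar f]_{[1/\ep]}\le Ce^{\bar f/2}s^{-1+\ep}\quad\text{on }\{\bar f\le(2-\ep)\log s\}.
\end{equation}
Their main tool is the Lojasiewicz inequality \cite[Theorem 1.3]{FL}
\begin{equation}\label{eq:FLloj}
|\WW_z(\tau)-\Theta|\le C\big(\WW_z(\tau/2)-\WW_z(2\tau)\big)^\beta,\qquad \beta<3/4 .
\end{equation}
Strong uniqueness was extended to other Einstein factors by Fang--Li \cite{FLb} and, in full generality, by Li \cite{Li}. For round cylinders, the rate in \cite{Li} is again $s^{-1+\ep}$ on a region of radius $O(\sqrt{\log s})$. Bamler--Lai \cite{BL} gave another proof of the uniqueness of cylindrical tangent flows. They also obtained expansions to all orders for ancient flows, in a harmonic map heat flow gauge and on regions of radius $A\sqrt{\log|s|}$.

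Much more is known under symmetry. Angenent--Knopf \cite{AK} constructed rotationally and reflection symmetric neckpinches which converge at the rate $1/s$ and have an explicit profile on $\{|x|\le K\sqrt s\}$. Their formal computations suggest the same behavior without symmetry. For mean curvature flow, the corresponding general theorem is due to Sun--Xue \cite{SX}. Our main result establishes it for Ricci flow, in the gauge of \eqref{eq:FL}. Set
\[
\xx:=(1+|x|^2)^{1/2},\qquad \gamma_m:=\min\Big\{\frac12,\frac2{m-1}\Big\}.
\]

\begin{thm}[Optimal strong uniqueness]\label{thm:main}
Let $z$ be a cylindrical singularity. There exist an embedding $\psi:\bar M\to M$ and an integer $r\in\{0,\dots,k\}$ such that, with
\[
U(x,s):=1+\frac1{4s}\sum_{i=1}^r(x_i^2-2),
\]
the following hold for every $l\ge0$. All norms are those of $\bar g$.
\begin{enumerate}
\item For any $K,\ep>0$ and all sufficiently large $s$, we have on $\{|x|\le K\sqrt s\}$
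\begin{equation}\label{eq:main}
\big[\psi^*g(s)-(g_E+Ug_S)\big]_l+\big[\psi^*f(s)-\bar f-\tfrac m2\log U\big]_l\le s^{-2+\ep}\xx^3 .
\end{equation}
In particular, on the same region,
\begin{equation}\label{eq:main2}
[\psi^*g(s)-\bar g]_l+[\psi^*f(s)-\bar f]_l\le C(n,l)\,\frac{\xx^2}s .
\end{equation}
\item If $r=0$, the left side of \eqref{eq:main2} is $O(e^{-\gamma_ms})$ on every compact set. It is $O(e^{-\gamma s})$ on $\{|x|\le e^{\gamma s}\}$ for some $\gamma>0$ independent of $l$.
\end{enumerate}
\end{thm}

We call $r$ the \textbf{rank} of $z$. Compared with \eqref{eq:FL}, estimate \eqref{eq:main2} removes the loss in the rate, replaces the exponential weight by a quadratic one, and enlarges the radius from $\sqrt{\log s}$ to $K\sqrt s$. If $r\ge1$, then \eqref{eq:main} shows that the rate and the weight are exact. It also shows that $\psi^*g(s)-\bar g\to0$ uniformly on $\{|x|\le L(s)\}$ if and only if $L(s)=o(\sqrt s)$. The examples of \cite{AK} and their products with flat tori have $r=1$, so this case occurs for all $n$ and $k$. The number $\gamma_m$ comes from the spectrum of the cylinder; we do not prove that it is attained.

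The second result reaches the endpoint of \eqref{eq:FLloj}.

\begin{thm}[Optimal Lojasiewicz inequality]\label{thm:loj}
At every cylindrical singularity, \eqref{eq:FLloj} holds for small $\tau$ with $\beta=3/4$ and $C=C(n)$. More precisely:
\begin{enumerate}
\item If $r\ge1$, then for every $\ep>0$, as $s=|\log\tau|\to\infty$,
\[
\Theta-\WW_z(\tau)=\frac{mr}{12s^3}+O(s^{-4+\ep}),\qquad \WW_z(\tau/2)-\WW_z(2\tau)=\frac{mr\log2}{2s^4}+O(s^{-5+\ep}).
\]
Hence \eqref{eq:FLloj} fails for every $\beta>3/4$.
\item If $r=0$, then \eqref{eq:FLloj} holds for small $\tau$ with $\beta=1$.
\end{enumerate}
\end{thm}

We call $z$ \textbf{nondegenerate} if $r=k$. In this case the profile on $\{|x|\le K\sqrt s\}$ controls the flow in a fixed neighborhood of the singularity.

\begin{cor}\label{cor:iso}
If $z$ is nondegenerate, there are an open set $\UU\subset M$ and a nonempty compact set $\Sigma\subset\UU$ with the following properties.
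\begin{enumerate}
\item As $t\to0$, we have $\nu_{z;t}(\UU)\to1$, $\operatorname{diam}_{G(t)}\Sigma\to0$ and $\sup_{\UU}|\Rm|=O(|t|^{-1})$.
\item On $\UU\setminus\Sigma$, the metrics $G(t)$ converge locally smoothly to a metric $G(0)$. If $d$ is the $G(0)$-distance to the end determined by $\Sigma$, then
\[
\scal(G(0))=(4m+o(1))\frac{|\log d|}{d^2}\quad\text{as }d\to0 .
\]
\end{enumerate}
\end{cor}

\subsection*{Outline of the Proof of Theorem \ref{thm:main}}

We start from the results of \cite{FL} and study the shrinker operator $\Phi=g/2-\Ric-\na^2f$ together with Perelman's density $w$. The first satisfies a forward parabolic equation and the second a backward one. For both equations, the drift carries information toward larger values of $f$.

\textbf{(A)} If the flow is almost a cylindrical shrinker on $\{f<\Lambda\}$, it remains so on $\{f<(1+c)\Lambda\}$, with the error multiplied by a constant. Iterating this gives a region of polynomial size.

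\textbf{(B)} On such a region, powers of $f$ are barriers for both equations. Thus decay on compact sets spreads outward with only linear growth in $f$.

\textbf{(C)} The neutral mode satisfies the matrix equation $\dot A=-4A^2$ up to a small error. This produces the rank and the function $U$.

\textbf{(D)} The Ricci tensor satisfies almost the same linear equation as $\Phi$. We apply (B) to $\Phi-(\partial_sU)\Ric$ and obtain an error small enough for (A) to reach the scale $f\sim s$.

Alternating extension and improvement goes back to Colding--Ilmanen--Minicozzi \cite{CIM} and is central to \cite{CM,FL,Li}. The comparison of the potential with a solution of the heat equation, used in (A), is an idea of \cite[Section 6]{FL}. The quadratic term in (C) is the obstruction found in \cite{CM}. Quadratic equations for neutral modes are familiar from semilinear blow-up \cite{FK,Vel} and from geometric flows \cite{AK,SX,DH,BL}.

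\subsection*{Organization of the Paper}

Section \ref{sec:pre} collects the equations and the quoted results. Sections \ref{sec:ext}--\ref{sec:int} carry out (A)--(D) and prove Theorem \ref{thm:main}(i). Section \ref{sec:loj} proves Theorem \ref{thm:loj} and Theorem \ref{thm:main}(ii). Section \ref{sec:iso} proves Corollary \ref{cor:iso}.

\section{Preliminaries}\label{sec:pre}

Constants may depend on the flow and on the parameters $l,K,\ep$, but not on $s$. An estimate containing $l$ or $\ep$ is asserted for every $l\ge0$ and every small $\ep>0$, and we rename $\ep$ freely. Derivatives and pointwise norms refer to the evolving metric, and bars refer to the cylinder.

\subsection*{Evolution equations}

On the Ricci flow $G(t)$, put $\tau=-t$, $\square=\partial_t-\Delta$ and $\square^*=-\partial_t-\Delta+\scal$. For a function $F$, define
\[
\Phi[F]:=\frac G2-\tau\Ric-\na^2F,\qquad w[F]:=2\Delta F+\tau\scal+\frac{F-|\na F|^2}\tau-n .
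\]
The Lichnerowicz heat operator satisfies $(\partial_t-\Delta_L)\Ric=0$ and $(\partial_t-\Delta_L)\na^2F=\na^2\square F$. From this and a direct calculation,
\begin{equation}\label{eq:id1}
(\partial_t-\Delta_L)\Phi[F]=-\na^2\square F,\qquad
\frac{\tau\,\square^*(\tau^{-n/2}e^{-F/\tau})}{\tau^{-n/2}e^{-F/\tau}}=\square F+w[F]+\frac n2 .
\end{equation}
If $\square F=-\Theta-n/2$, then $\square\Delta F=2\langle\Ric,\na^2F\rangle$ and $\square|\na F|^2=-2|\na^2F|^2$. Together with $\square\scal=2|\Ric|^2$, these give
\begin{equation}\label{eq:id2}
\square\big(\tau(w[F]-\Theta)\big)=2|\Phi[F]|^2 .
\end{equation}
For $F=\tau f_z$ and $w=w[F]$, equation \eqref{eq:id1} and Perelman's results \cite[Section 9]{Per} give
\begin{equation}\label{eq:id3}
\square F=-w-\frac n2,\qquad(\partial_t+\Delta-2\na f_z\cdot\na)w=\frac2\tau|\Phi[F]|^2,\qquad w\le0 .
\end{equation}

In the modified flow, the corresponding quantities are
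\[
\Phi=\frac g2-\Ric-\na^2f,\qquad w=2\Delta f-|\na f|^2+\scal+f-n .
\]
We have $\partial_sg=2\Phi$ and $\partial_sf=\Tr\Phi$, so the probability measure $\mathrm d\nu=(4\pi)^{-n/2}e^{-f}\dd V_g$ is independent of $s$. On symmetric $2$-tensors, let
\[
\LL T:=\Delta_fT+2\Rm(T),\qquad \na_sT:=\partial_sT-\Phi T-T\Phi,
\]
where $\Delta_f=\Delta-\na_{\na f}$ and $\Rm(g)=\Ric$. Then $\partial_s|T|^2=2\langle\na_sT,T\rangle$. The equations above and the weighted Bianchi identity become
\begin{gather}
(\na_s-\LL)\Phi=\na^2w,\qquad(\na_s-\LL)\Ric=-\Ric,\label{eq:Phi}\\
(\partial_s+\Delta_f)w=2|\Phi|^2,\qquad\na w=-2\Div_f\Phi .\label{eq:w}
\end{gather}
Since $\Phi(\na f)=\Div\Phi-\Div_f\Phi$, the vector field $X:=\na f$ satisfies
\begin{equation}\label{eq:X}
\partial_sX=\na\Tr\Phi-2\Div\Phi-\na w .
\end{equation}
Finally, put $W(s):=\int w\dd\nu=\WW_z(e^{-s})$, so that $W'=2\int|\Phi|^2\dd\nu$, and let
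\[
D(s):=\Theta-W(s),\qquad E(s):=W(s+\log2)-W(s-\log2).
\]
Here $E>0$, since otherwise the flow would be a compact shrinker.

\subsection*{Known results}

\begin{thm}[Fang--Li]\label{thm:FL}
Let $z$ be a cylindrical singularity. The following hold for large $s$.
\begin{enumerate}
\item For a fixed embedding $\psi:\bar M\to M$, we have $[\psi^*g-\bar g]_5+[\psi^*f-\bar f]_5\le Ce^{\bar f/2}s^{-9/10}$ on $\{\bar f\le\log s\}$.
\item $0\le D(s)\le Cs^{-3+\ep}$.
\item Fix $\eta\in(0,1)$ and put $\Lambda=(1-\eta)\log(1/E(s))$. There is an embedding $\varphi:\{\bar f\le\Lambda\}\to M$, depending on $s$, with $[\varphi^*g-\bar g]_5+[\varphi^*f-\bar f]_5\le e^{(\bar f-\Lambda)/4}$.
\end{enumerate}
\end{thm}

These statements are in \cite{FL}: see Theorem 1.2 for (i), the proof of Theorem 7.1 for (ii), and Theorem 6.25 for (iii). We also use the global bounds $\scal\ge-C$ and $f\ge-C$ \cite[Theorem 2.13]{FL}, and Perelman's noncollapsing theorem. Pseudolocality is used in the following form \cite{Per,Lu}: if a unit ball has $|\Rm|\le C_1$ and volume at least $1/C_1$, then the curvature near its center stays bounded for a definite time, with constants depending only on $n$ and $C_1$.

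We identify $\bar M$ with $\psi(\bar M)$ and put $h:=g-\bar g$. Since $\nu$ is independent of $s$, it agrees on $\bar M$ with the Gaussian measure $\bar\nu$ of the cylinder. Hence $\bar M$ has full measure in $M$, and
\begin{equation}\label{eq:det}
f=\bar f+\tfrac12\log\det(\bar g^{-1}g).
\end{equation}

\begin{lem}\label{lem:w}
We have $w\le\Theta$ on $M$. In particular, $\|w-\Theta\|_{L^1(\nu)}=D(s)$.
\end{lem}

\begin{proof}
Let $\zeta$ be smooth, convex and nondecreasing, and let it vanish exactly on $(-\infty,\Theta]$. By \eqref{eq:w}, $\int\zeta(w)\dd\nu$ is nondecreasing in $s$. It tends to $0$ by dominated convergence, because $w\le0$ and $w\to\Theta$ on $\bar M$. Hence it vanishes.
\end{proof}

\subsection*{The stability operator of the cylinder}

Sobolev norms and $L^2$ products are taken with respect to $(\bar g,\bar\nu)$, and $\|\cdot\|$ is the $L^2$-norm. We use the standard Gaussian inequalities
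\begin{equation}\label{eq:gauss}
\|\xx T\|\le C\|T\|_{H^1},\qquad\|T\|_{H^l}\le C\|T\|^{1-l/l'}\|T\|_{H^{l'}}^{l/l'}\quad(l<l').
\end{equation}
Let $\KK_0:=\{x^TAx-2\Tr A: A\text{ symmetric}\}$. For $v\in\KK_0$, both $\bar\LL(vg_S)$ and $\Div_{\bar f}(vg_S)$ vanish.

\begin{lem}\label{lem:spec}
There is an orthogonal $\bar\LL$-invariant decomposition
\[
L^2=\mathcal E_+\oplus\KK_0g_S\oplus\mathcal G\oplus\mathcal E_-
\]
of the symmetric $2$-tensors. The first three spaces are finite-dimensional, $\bar\LL>0$ on $\mathcal E_+$, and $\bar\LL\le-\gamma_m$ on $\mathcal E_-$. The $\mathcal G$-component of any $T\in H^1$ is bounded by $C\|\Div_{\bar f}T\|$.
\end{lem}

\begin{proof}
Separate variables. The Euclidean factor contributes $-j/2$ with $j\ge0$. On the unit sphere, the rough Laplacian $-\Delta$ has the following spectrum (see \cite{Bou}). On functions it is $0,m,2(m+1),\dots$. On $1$-forms it is $1$ on the differentials of first harmonics $Y$, and at least $m-1$ on their complement. On traceless symmetric tensors it is at least $2$. For $g_S$, these numbers are divided by $2(m-1)$. The operator $2\overline\Rm$ is $1$ on $g_S$, is $-1/(m-1)$ on traceless tensors tangent to the sphere, and vanishes on the other components.

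So the eigentensors with eigenvalue in $(-\gamma_m,0]$ are spanned by $\KK_0g_S$ and the following: $\mathrm dx_i\,\mathrm dx_j$; $Yg_S$ if $m=2$; and $x_iYg_S$ and $\mathrm dx_i\,\mathrm dY$ if $m\ge3$. Let $\mathcal G$ be the span of this list. Its elements are Lie derivatives of $\bar g$ along combinations of $x_i\partial_j$, $\bar\na Y$, $x_i\bar\na Y$ and $Y\partial_i$. The last assertion follows by integration by parts.
\end{proof}

\subsection*{A local maximum principle}

\begin{lem}\label{lem:local}
Let $G(t)$, $0\le t\le t'\le1$, be metrics with $|\Rm|+|\partial_tG|\le C_1$ on a relatively compact ball $B=B_{G(0)}(y,d)$, where $d$ is large. Suppose that $0\le v\le P$, that $v(\cdot,0)\le\delta$, and that $(\partial_t-\Delta)v\le C_1(|\na v|+v+\delta)$ wherever $v>0$. Then
\[
v\le C(\delta+Pe^{-cd^2})\quad\text{on }B_{G(0)}(y,cd)\times[0,t'],
\]
where $c$ and $C$ depend only on $n$ and $C_1$.
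\end{lem}

\begin{proof}
Let $\varrho=e^{C_1t}(1+d_t(y,\cdot)^2)^{1/2}$. For small $c_1$, the set $\{\varrho\le c_1d\}$ lies compactly in $B$. There $|\na\varrho|\le C$, and $(\partial_t-\Delta)\varrho\ge-C$ in the barrier sense. Compare $v$ on this set with $\delta e^{Ct}+P\exp(\mu(\varrho-c_1d)+C\mu^2t)$, where $\mu=c_2d$ and $c_2$ is small.
\end{proof}

\section{Extension of almost cylindrical regions}\label{sec:ext}

Fix a point $y_0\in\bar M$ with $x=0$. Let $\Omega_\Lambda(s)$ be the component of $\{f(\cdot,s)<\Lambda\}$ containing $y_0$. At each point, let $q$ be the distance from $\Rm$ to the set of all rotations of $\lambda\overline\Rm$ with $0\le\lambda\le1$. Define the gauge-invariant quantities
\[
\NN_l:=q+[\na\Rm]_l+[\Phi]_l+[w-\Theta]_l,\qquad\NN:=\NN_0 .
\]
Wherever $\NN\le1$, we have
\begin{equation}\label{eq:basic}
|\Rm|+|\na^2f|+|\partial_sf|+\big||\na f|^2-f\big|\le C .
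\end{equation}
Thus, if $\NN\le1$ on $\Omega_\Lambda(s)$, then $f$ has no critical point there above a fixed level. Above that level, the sublevel sets of $f$ in $\Omega_\Lambda(s)$ are connected and vary continuously with $s$.

\begin{prop}\label{prop:ext}
There are constants $c,\delta_0,\Lambda_0>0$ with the following property for large $s$. Let $\Lambda\ge\Lambda_0$ and $\delta\le\delta_0$, and suppose that $\NN\le\delta$ on $\Omega_\Lambda(s')$ for $|s'-s|\le1/10$. Then
\[
\NN_l\le C_l(\delta+e^{-c\Lambda})\quad\text{on }\Omega_{(1+c)\Lambda}(s).
\]
\end{prop}

\begin{proof}
We work in the original gauge and write $f=f_z$ and $F=\tau f$. Put $t_j=-1+j\sigma$ and $\tau_j=-t_j$, where $\sigma\le1/100$ is fixed in Step 1. Rescale so that $s$ corresponds to $t_1$. The hypothesis then holds for $t\in[t_0,t_5]$. During this time the base point moves a bounded distance.

Let $V_\theta:=\Omega_{\theta\Lambda}$ at time $t_0$, regarded as a fixed subset of $M$. By \eqref{eq:basic}, the distance from $V_\theta$ to $M\setminus V_{\theta'}$ is at least $c\sqrt\Lambda$ when $\theta<\theta'\le1$. Thus each use of Lemma \ref{lem:local} costs a small decrease of $\theta$ and an error $e^{-c\Lambda}$, which absorbs any power of $\Lambda$. Only finitely many values of $\theta$ will be used. Put $\delta':=\delta+e^{-c\Lambda}$.

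\smallskip
\emph{Step 1: curvature.} By noncollapsing and pseudolocality, we can fix $\sigma$ so that $|\Rm|\le C$ on $V_\theta\times[t_0,t_5]$ for each $\theta<1$. Shi's estimates and the initial bound give $|\na\Rm|\le C$ there. Since $\square|\na\Rm|\le C|\na\Rm|$, Lemma \ref{lem:local} improves this to $|\na\Rm|\le C\delta'$. Interior estimates then give $|\na^2\Rm|\le C\delta'(t-t_0)^{-1/2}$, and $[\na\Rm]_l\le C_l\delta'$ for $t\ge t_{1/2}$.

In an evolving orthonormal frame, $\Rm$ therefore solves Hamilton's reaction ODE with an error whose time integral is $O(\delta')$. The solution of that ODE starting at $\lambda\overline\Rm$ is $\lambda(1-\lambda+\lambda\tau)^{-1}\overline\Rm$. For $\lambda\in[0,1]$, this coefficient lies in $[0,1/\tau]$. Hence $q\le C\delta'$.

\smallskip
\emph{Step 2: an auxiliary potential.} Choose a smooth function $\tilde F(t_0)\le F(t_0)$ on $M$ which equals $F(t_0)$ on $\{F(t_0)\le\Lambda\}$ and is bounded in absolute value by $2\Lambda$. Extend it by solving $\square\tilde F=-\Theta-n/2$. By \eqref{eq:id3} and Lemma \ref{lem:w}, we have $\square(F-\tilde F)=\Theta-w\ge0$. Thus
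\begin{equation}\label{eq:order}
\tilde F\le F,\qquad|\tilde F|\le C\Lambda\qquad\text{on }M\times[t_0,t_5].
\end{equation}
The local Bernstein estimate and the initial bounds \eqref{eq:basic} give $[\tilde F]_2\le C\Lambda$ on $V_\theta$. So $\tilde\Phi:=\Phi[\tilde F]$ and $\tilde w:=w[\tilde F]$ are bounded there by $C\Lambda^2$.

Apply Lemma \ref{lem:local} first to $|\tilde\Phi|$, using \eqref{eq:id1}, and then to $\tau|\tilde w-\Theta|$, using \eqref{eq:id2}. For each $\theta<1$, we obtain
\begin{equation}\label{eq:tilde}
|\tilde\Phi|+|\tilde w-\Theta|\le C\delta'\quad\text{on }V_\theta\times[t_0,t_5].
\end{equation}
The same bound holds for all derivatives when $t\ge t_{1/2}$. Consequently, on this set,
\begin{equation}\label{eq:tilde2}
|\na^2\tilde F|+|\partial_t\tilde F|\le C,\qquad|\na\tilde F|^2=\tilde F+O(1),\qquad\tilde F=F(t_0)+O(1).
\end{equation}

\smallskip
\emph{Step 3: forward comparison.} Let $\theta<\tau_5$. As long as $V_\theta\subset\Omega_\Lambda(t)$, we have $|\partial_tF|\le C$ on $V_\theta$, and so $f\le(\theta\Lambda+C)/\tau_5<\Lambda$ there. Hence this inclusion holds for all $t\in[t_0,t_5]$. Applying Lemma \ref{lem:local} to $F-\tilde F$, we get
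\begin{equation}\label{eq:fwd}
|w-\Theta|+|F-\tilde F|\le C\delta'\quad\text{on }V_\theta\times[t_0,t_5],\text{ for each }\theta<\tau_5 .
\end{equation}

\smallskip
\emph{Step 4: backward comparison.} Put $\tilde f=\tilde F/\tau$, fix $\theta_1\in(\tau_1,1)$, and let $y\in\overline{V_{\theta_1}}$. Let $y(t)$ be the integral curve of $-2\na\tilde f$ with $y(t_1)=y$. By \eqref{eq:tilde2},
\[
\tilde F(y(t),t)=(\tau/\tau_1)^2\tilde F(y,t_1)+O(1).
\]
So $y(t)$ stays in some $V_\theta$ with $\theta<1$. Since $(\tau_4/\tau_1)^2<\tau_5$, it lies in the region of \eqref{eq:fwd} for $t\in[t_4,t_5]$.

Pull back by the flow of $-2\na\tilde f$. The pulled-back metric has time derivative $-2\Ric-4\na^2\tilde f$, which is bounded with all its derivatives. Hence the two statements about $y(t)$ also hold for a tube of radius $c\sqrt\Lambda$ around it. By \eqref{eq:order}, the function $\omega:=e^{\tilde f-f}$ takes values in $(0,1]$. In this gauge, \eqref{eq:id1} and \eqref{eq:id3} give
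\[
(\partial_t+\Delta)\omega=\tau^{-1}(\tilde w-\Theta)\omega,\qquad(\partial_t+\Delta)w=2\na(f-\tilde f)\cdot\na w+2\tau^{-1}|\Phi[F]|^2 .
\]
Apply Lemma \ref{lem:local} to $1-\omega$, backward from $t_5$, using \eqref{eq:tilde} and \eqref{eq:fwd}. With interior estimates, this gives $[f-\tilde f]_l\le C_l\delta'$ on a thinner tube for $t\in[t_1,t_4]$. There we have $[\Phi[F]]_l\le C_l\delta'$ and $|w|\le C\Lambda$. The same argument for $w-\Theta$, backward from $t_4$, gives $[w-\Theta]_l\le C_l\delta'$ at $(y,t_1)$.

Thus $\NN_l\le C_l\delta'$ on $\overline{V_{\theta_1}}$ at time $t_1$. On $\partial V_{\theta_1}$ we have $f(t_1)=\theta_1\Lambda/\tau_1+O(1)$. Since $\theta_1>\tau_1$, the set $V_{\theta_1}$ contains $\Omega_{(1+c)\Lambda}(t_1)$.
\end{proof}

Applying the proposition $\lceil\log\lambda/\log(1+c)\rceil$ times gives the following.

\begin{cor}\label{cor:iter}
There is a constant $N$ with the following property. Suppose that $\lambda\ge2$, $\Lambda\ge\Lambda_0$, $\lambda^N(\delta+e^{-c\Lambda})\le\delta_0$, and $s-N\log\lambda$ is large. If $\NN\le\delta$ on $\Omega_\Lambda(s')$ for $|s'-s|\le N\log\lambda$, then $\NN_l\le C_l\lambda^N(\delta+e^{-c\Lambda})$ on $\Omega_{\lambda\Lambda}(s)$.
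\end{cor}

\begin{defn}
Let $0<a\le1$. An estimate holds \textbf{on $\RR_a$} if, for every $K$, it holds on $\Omega_{Ks^a}(s)$ for large $s$, with constants depending on $K$. We call $a$ \textbf{admissible} if there is $b\in(0,1/2]$ such that $\NN_l=O(s^{-b})$ on $\RR_a$ for all $l$.
\end{defn}

\begin{cor}\label{cor:adm}
All sufficiently small $a>0$ are admissible. Moreover, suppose that $\NN=O(s^{-1/2})$ on $\RR_a$, and let $0<\eta<1/(2N)$ with $a+\eta\le1$. Then $\NN_l=O(s^{-1/2+N\eta})$ on $\RR_{a+\eta}$.
\end{cor}

\begin{proof}
Theorem \ref{thm:FL}(i) gives $\NN\le s^{-1/2}$ on $\Omega_{(\log s)/2}(s)$. Both assertions now follow from Corollary \ref{cor:iter} with $\lambda=s^\eta$, where $\eta$ is taken small for the first.
\end{proof}

\section{Growth estimates for the shrinker operator}\label{sec:growth}

In this section, $a$ is admissible with exponent $b$, and $\ff:=1+|f|$. Note that $\ff\le Cs$ on $\RR_a$. ``On compact sets'' means on each fixed compact subset of $\bar M$.

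If $T_S$ denotes the part of $T$ tangent to the sphere, then
\[
2\langle\overline\Rm(T),T\rangle=\frac{(\Tr T_S)^2-|T_S|^2}{m-1}\le|T|^2 .
\]
So on $\RR_a$, the bound on $q$ gives
\begin{equation}\label{eq:kato}
(\partial_s-\Delta_f)|T|\le(1+Cs^{-b})|T|+|(\na_s-\LL)T| .
\end{equation}

\begin{lem}\label{lem:barrier}
Let $p>1$ and $\beta\le\beta_0+b$, and fix a sign. Suppose that $v=O(s^{-\beta_0})$ on compact sets. Suppose also that on $\RR_a$ we have $0\le v\le s^C$ and, wherever $v>0$,
\[
(\pm\partial_s-\Delta_f)v\le(1+Cs^{-b})v+Cs^{-\beta}\ff^p .
\]
Then $v\le C(s^{-\beta_0}\ff+s^{-\beta}\ff^p)$ on $\RR_a$.
\end{lem}

\begin{proof}
Fix $K$ and let $\mathcal H=\pm\partial_s-\Delta_f-1-Cs^{-b}$. By \eqref{eq:basic}, both $(\pm\partial_s-\Delta_f)f$ and $|\na f|^2$ equal $f+O(1)$. Choose $A_1$, then $A\ge2A_1$, and then $s_0$, all large. On $\Omega_{Ks^a}(s)\cap\{f\ge A\}$ with $s\ge s_0$, we have
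\begin{gather*}
\mathcal H\big(s^{-\beta_0}(f-A_1)\big)\ge-Cs^{-\beta_0-b}f,\qquad\mathcal H(s^{-\beta}f^p)\ge\tfrac{p-1}2s^{-\beta}f^p,\\
\mathcal H(e^{f/2-Ks^a/3})\ge0,\qquad\mathcal H(e^{f/2+s})\ge0 .
\end{gather*}
Consider
\[
B:=C_1s^{-\beta_0}(f-A_1)+C_2s^{-\beta}f^p+e^{f/2-Ks^a/3}.
\]
The boundary $\{f=A\}$ stays in a compact set. We can therefore choose $C_1$ so that $B\ge v$ there and at $s=s_0$. On $\{f=Ks^a\}$, the last term of $B$ exceeds $s^C$. Since $\beta\le\beta_0+b$, a large $C_2$ gives $\mathcal HB\ge\mathcal Hv$.

For the plus sign, the maximum principle gives $v\le B$. For the minus sign, apply it on $[s_0,s_1]$ to $B+s_1^Ce^{f/2+s-s_1}$ and let $s_1\to\infty$. The last term of $B$ is negligible on $\Omega_{Ks^a/2}(s)$, and $K$ is arbitrary.
\end{proof}

We always combine this lemma with interior estimates, as follows. Suppose that $(\na_s-\LL)T=S$ or $(\partial_s+\Delta_f)T=S$, and that $|T|+[S]_l\le Cs^{-\beta}\ff^p$ on $\RR_a$ for all $l$. Then $[T]_l\le Cs^{-\beta}\ff^p$ on $\RR_a$. Indeed, pulling back by the flow of $\pm\na f$ removes the drift. It leaves coefficients that are bounded with all derivatives, and $\ff$ changes by a bounded factor on a unit parabolic ball.

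By Lemma \ref{lem:w}, Theorem \ref{thm:FL}(ii) and interpolation, we have $[w-\Theta]_l=O(s^{-3+\ep})$ on compact sets. Since $2\int_s^\infty\!\int|\Phi|^2\dd\nu=D(s)$, the local $L^2$--$L^\infty$ estimate for \eqref{eq:Phi} then gives
\begin{equation}\label{eq:start}
\Phi=O(s^{-3/2+\ep})\quad\text{on compact sets}.
\end{equation}

\begin{prop}\label{prop:growth}
Suppose that $\Phi=O(s^{-\beta})$ on compact sets, where $1+a\le\beta\le2$. Then on $\RR_a$,
\begin{equation}\label{eq:growth}
[\Phi]_l\le Cs^{-\beta}\ff,\qquad[w-\Theta]_l\le Cs^{1-2\beta+\ep}\ff .
\end{equation}
For every $K$ and large $s$, we have $\Omega_{Ks^a/2}(s)\subset\{\bar f\le Ks^a\}\subset\Omega_{2Ks^a}(s)$. On these sets, $\ff$ is comparable to $\xx^2$, the norms $[\,\cdot\,]_l$ of $g$ and $\bar g$ are uniformly equivalent, and
\begin{equation}\label{eq:h}
[h]_l+[X-\bar\na\bar f]_l\le Cs^{1-\beta}\xx^2 .
\end{equation}
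\end{prop}

\begin{proof}
Suppose that $[\Phi]_l\le Cs^{-\beta'}\ff$ on $\RR_a$ for some $\beta'\in[0,\beta]$. This is true for $\beta'=0$. Then $[|\Phi|^2]_l\le Cs^{-\beta'-b}\ff$. Take $p=1+b/2$. Lemma \ref{lem:barrier} for $\Theta-w$, with the minus sign and $\beta_0=5/2$, gives
\[
[w-\Theta]_l\le Cs^{-\beta'-b}\ff^p .
\]
By \eqref{eq:Phi} and \eqref{eq:kato}, the lemma now applies to $|\Phi|$ with $\beta_0=\beta$. It gives
\[
[\Phi]_l\le Cs^{-\min\{\beta,\,\beta'+b/2\}}\ff .
\]
After finitely many steps we reach the first estimate in \eqref{eq:growth}. Then $[|\Phi|^2]_l\le Cs^{1-2\beta}\ff$. The second estimate follows from the lemma with $\beta_0=3-\ep$ and $p=1+\ep$.

Next, fix a large $s$. The compact connected set $\{\bar f\le Ks^a\}$ lies in $\Omega_{2Ks'^a}(s')$ for all sufficiently large $s'$. Decrease $s'$ to $s$. As long as the inclusion holds, $|\partial_{s'}f|\le Cs'^{-\beta}\ff$, so $\log\ff$ changes by $O(s^{1-\beta})$. The inclusion therefore persists, and $\ff=(1+o(1))(1+|\bar f|)$. This also gives the other inclusion.

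At each point of this set, we now have
\[
\int_s^\infty\big([\Phi]_l+[w-\Theta]_l\big)\dd s'\le Cs^{1-\beta}\xx^2\le C .
\]
The evolution of $g$ and of its Christoffel symbols, Gronwall's inequality and induction on $l$ show that $g(s')\to\bar g$ smoothly. They also give the uniform equivalence of the norms. Integrating $\partial_sg=2\Phi$ and \eqref{eq:X} from infinity proves \eqref{eq:h}.
\end{proof}

\section{Asymptotics on compact sets}\label{sec:inner}

Fix a smooth function $\chi_0:\R\to[0,1]$ which equals $1$ on $(-\infty,-1]$ and $0$ on $[0,\infty)$. Given $\Lambda(s)$, put $\chi:=\chi_0(\bar f-\Lambda(s))$. Since $\nu=\bar\nu$, we have $\nu(\{\chi<1\})\le C\Lambda^{k/2}e^{-\Lambda}$. A dot denotes $\partial_s$.

\begin{prop}\label{prop:inner}
After a rotation of $\R^k$, there is $r\in\{0,\dots,k\}$ such that, with $U$ as in Theorem \ref{thm:main},
\[
\big[\Phi-\tfrac12\dot Ug_S\big]_l=O(s^{-3+\ep})\quad\text{on compact sets}.
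\]
\end{prop}

\begin{proof}
Take an admissible $a<1/4$ and $\Lambda=s^a$. All cutoff errors then decay faster than any power of $s$, and we omit them. Let $ug_S$ be the projection of $\chi h$ to $\KK_0g_S$.

By \eqref{eq:start} and Proposition \ref{prop:growth}, the tensors $\chi h$, $\chi\Phi$, $ug_S$ and $\dot ug_S$ are bounded in every $H^l$. Hence, by \eqref{eq:gauss}, polynomial $L^2$-decay of a linear combination of them implies decay in every polynomially weighted Sobolev norm. Only an $\ep$ is lost in the exponent.

\smallskip
\emph{Step 1: the other modes.} Suppose that $\Phi=O(s^{-\beta})$ on compact sets, with $5/4\le\beta\le2$. By \eqref{eq:det}, we have $|(\LL-\bar\LL)\Phi|\le C\xx[h]_2[\Phi]_2$, and likewise for the divergence. So \eqref{eq:Phi}, \eqref{eq:w} and Proposition \ref{prop:growth} give
\[
\|(\partial_s-\bar\LL)(\chi\Phi)\|+\|\Div_{\bar f}(\chi\Phi)\|\le Cs^{1-2\beta+\ep}.
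\]
We use Lemma \ref{lem:spec}. Integrate the $\mathcal E_+$-component from infinity and the $\mathcal E_-$-component from $s/2$, and bound the $\mathcal G$-component by the divergence. This yields
\begin{equation}\label{eq:modes}
\|\chi\Phi-\tfrac12\dot ug_S\|\le Cs^{1-2\beta+\ep}.
\end{equation}

\smallskip
\emph{Step 2: the neutral mode.} Let $\PP(H)$ be the shrinker operator of the metric $\bar g+H$ with the potential \eqref{eq:det}, so that $\Phi=\PP(h)$. For small $[H]_2$, Taylor expansion gives
\[
\PP(H)=\tfrac12\bar\LL H+\Div_{\bar f}^*\Div_{\bar f}H+\PP_2(H,H)+O(\xx[H]_2^3),
\]
where $|\PP_2(H,H')|\le C\xx[H]_2[H']_2$. For the linear term, see \cite[Lemma 4.6]{FL}. That term is orthogonal to $\KK_0g_S$. Thus, for each $v\in\KK_0$,
\begin{equation}\label{eq:neutral}
\langle\dot ug_S,vg_S\rangle=2\langle\PP_2(\chi h,\chi h),vg_S\rangle+O\Big(\int\xx^3[\chi h]_2^3\dd\bar\nu\Big).
\end{equation}
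By the Cauchy--Schwarz inequality on dyadic intervals and Theorem \ref{thm:FL}(ii),
\[
\|\chi h\|\le C\sum_{j\ge0}\big(2^js\,D(2^js)\big)^{1/2}\le Cs^{-1+\ep}.
\]
So \eqref{eq:neutral} gives $\|\dot u\|\le Cs^{-2+\ep}$. By \eqref{eq:modes} with $\beta=3/2-\ep$, it follows that $\Phi=O(s^{-2+\ep})$ on compact sets. We may now use \eqref{eq:modes} with $\beta=2-\ep$. Integrating the result from infinity, we get
\begin{equation}\label{eq:modes2}
\|\chi\Phi-\tfrac12\dot ug_S\|\le Cs^{-3+\ep},\qquad\|\chi h-ug_S\|\le Cs^{-2+\ep}.
\end{equation}
Therefore $\chi h$ can be replaced by $ug_S$ in \eqref{eq:neutral}, with total error $O(s^{-3+\ep})$.

By the curvature formulas for a warped product, the part of $2\PP(ug_S)$ tangent to the sphere is
\[
\Big(\bar\Delta u-\tfrac12x\cdot\bar\na u+u-\frac{|\bar\na u|^2}{1+u}\Big)g_S .
\]
Its quadratic term is $-|\bar\na u|^2g_S$. Write $u=x^TAx-2\Tr A$. Then $|\bar\na u|^2=4x^TA^2x$, and projecting to $\KK_0$ gives
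\begin{equation}\label{eq:ode}
\dot A=-4A^2+O(s^{-3+\ep}).
\end{equation}

\smallskip
\emph{Step 3: the matrix equation.} Put $B=4sA$, and let a prime denote $\mathrm d/\mathrm d\log s$. Then $B'=B-B^2+O(s^{-1+\ep})$. By Weyl's inequality, each ordered eigenvalue $\lambda$ of $B$ satisfies, almost everywhere,
\[
\lambda'=\lambda-\lambda^2+O(s^{-1+\ep}).
\]
Fix $\eta>0$. A value $\lambda\le-\eta$ at a late time would force blow-up in finite time. A value $\lambda\ge\eta$ at a late time forces $\lambda\to1$. Hence $\lambda$ tends to $0$ or $1$.

Linearize at the limit, and integrate from infinity if the limit is $0$ and forward if it is $1$. In both cases $\lambda-\lambda^2=O(s^{-1+\ep})$. Thus $B'=O(s^{-1+\ep})$, and $B=\Pi+O(s^{-1+\ep})$ for an orthogonal projection $\Pi$. Rotate so that $\Pi$ projects onto the first $r$ coordinates. Then \eqref{eq:ode} gives $\dot A=-\Pi/(4s^2)+O(s^{-3+\ep})$, and the proposition follows from \eqref{eq:modes2}.
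\end{proof}

\section{Strong uniqueness in the intermediate region}\label{sec:int}

By Proposition \ref{prop:inner}, we can apply Proposition \ref{prop:growth} with $\beta=2$ to every admissible $a$. Set
\[
Z:=\Phi-\dot U\,\Ric,\qquad\hat g:=g_E+Ug_S,\qquad\hat h:=g-\hat g .
\]
Then $\hat h\to0$ at each point as $s\to\infty$, and
\begin{equation}\label{eq:e}
\partial_s\hat h=2Z+\dot U(2\Ric-g_S).
\end{equation}
We note that $[\dot U]_l\le Cs^{-2}\xx^2$ and $[\na\dot U]_l\le Cs^{-2}\xx$.

\begin{lem}\label{lem:Z}
If $a$ is admissible, then $[Z]_l\le Cs^{-3+\ep}\xx^3$ on $\RR_a$.
\end{lem}

\begin{proof}
By \eqref{eq:Phi},
\[
(\na_s-\LL)Z=\na^2w-\big((\partial_s-\Delta_f-1)\dot U\big)\Ric+2\na_{\na\dot U}\Ric .
\]
Since $(\bar\Delta_{\bar f}+1)\dot U=0$, we have
\[
(\partial_s-\Delta_f-1)\dot U=\ddot U-(\Delta-\bar\Delta)\dot U+(X-\bar\na\bar f)\dot U .
\]
Estimate \eqref{eq:h} bounds $h$, $X-\bar\na\bar f$ and $\na\Ric$ by $C\xx^2/s$, with all derivatives. Together with \eqref{eq:growth}, this gives
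\[
[(\na_s-\LL)Z]_l\le Cs^{-3+\ep}\xx^3 .
\]
On compact sets, $Z=O(s^{-3+\ep})$ by Proposition \ref{prop:inner} and \eqref{eq:h}. Now apply \eqref{eq:kato} and Lemma \ref{lem:barrier} with $p=3/2$.
\end{proof}

\begin{prop}\label{prop:one}
We have $\NN_l=O(s^{-1/2+\ep})$ on $\RR_1$. In particular, $a=1$ is admissible.
\end{prop}

\begin{proof}
Let $a<1$ be admissible. On $\RR_a$, we have
\[
U\ge1-C/s,\qquad[\bar\na U]_l\le Cs^{-1/2},\qquad[\bar\na^2U]_l\le C/s .
\]
Hence $[2\Ric(\hat g)-g_S]_l\le C/s$, and so $[2\Ric(g)-g_S]_l\le C([\hat h]_{l+2}+s^{-1})$. Integrating \eqref{eq:e} at a fixed point gives
\[
[\hat h]_l(s)\le Cs^{-2+\ep}\xx^3+C\xx^2\int_s^\infty[\hat h]_{l+2}(s')\,\frac{\mathrm ds'}{s'^2}.
\]
Start from $[\hat h]_l\le C\xx^2/s$, which holds for all $l$ by \eqref{eq:h}. Iterating, we find for every $j$ that
\[
[\hat h]_l\le C_j\big(s^{-2+\ep}\xx^3+(\xx^2/s)^j\big).
\]
Since $a<1$, a large $j$ and a small $\ep$ give $[\hat h]_l\le Cs^{-1/2}$.

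For the metric $\hat g$, both $q$ and $|\na\Rm|$ are $O(s^{-1/2})$. With \eqref{eq:growth}, this shows that $\NN=O(s^{-1/2})$ on $\RR_a$. By Corollary \ref{cor:adm}, $a+\eta$ is admissible whenever $\eta<1/(2N)$ and $a+\eta\le1$. So every $a<1$ is admissible. Finally, apply that corollary with $a=1-\eta$ and $\eta$ arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
We work on $\RR_1$, which is equivalent to the regions $\{|x|\le K\sqrt s\}$ by Proposition \ref{prop:growth}. Since $\Phi=Z+\dot U\Ric$, Lemma \ref{lem:Z} and Proposition \ref{prop:one} give
\[
[\na\Phi]_l\le C\big(s^{-3+\ep}\xx^3+s^{-2}\xx+s^{-5/2+\ep}\xx^2\big)\le Cs^{-2+\ep}\xx .
\]
By the variation formula for the Ricci tensor, $\partial_s\Ric$ is a linear combination of contractions of $\na^2\Phi$. Integrating from infinity, we obtain $[2\Ric-g_S]_l\le Cs^{-1+\ep}\xx$. Hence \eqref{eq:e} yields
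\begin{equation}\label{eq:Phifinal}
[2\Phi-\dot Ug_S]_l=[\partial_s\hat h]_l\le Cs^{-3+\ep}\xx^3 .
\end{equation}
One more integration gives $[\hat h]_l\le Cs^{-2+\ep}\xx^3$. The estimate for $f$ follows from \eqref{eq:det}. The constant is absorbed by increasing $\ep$, which proves \eqref{eq:main}. For $\ep<1/2$, its right side is $o(\xx^2/s)$, and \eqref{eq:main2} follows.
\end{proof}

\section{Optimal Lojasiewicz inequalities}\label{sec:loj}

In this section, the cutoff $\chi$ is defined using $\Lambda(s)=2\max\{s,s_2\}$ for some $s_2\ge0$. We write $\vartheta:=\Lambda^Ce^{-\Lambda/2}$, where $C$ may increase from line to line. This bounds the $L^2$-norms of all cutoff errors.

\begin{lem}\label{lem:tail}
Suppose that for $s\ge s_1$ we have $\NN_1\le1$ on $\{\bar f\le\Lambda(s)\}$, and that $g$ is uniformly equivalent to $\bar g$ there. Then
\[
D(s_1)=2\int_{s_1}^\infty\!\!\int\chi^2|\Phi|^2\dd\nu\dd s+O\Big(\int_{s_1}^\infty\vartheta^2\dd s\Big).
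\]
\end{lem}

\begin{proof}
By \eqref{eq:w},
\[
\frac{\mathrm d}{\mathrm ds}\int\chi^2(w-\Theta)\dd\nu=2\int\chi^2|\Phi|^2\dd\nu+O(\vartheta^2),
\]
and the integral on the left tends to $0$. For the rest of $M$, integration by parts gives
\[
\int(1-\chi^2)w\dd\nu=\int(1-\chi^2)(|\na f|^2+\scal+f-n)\dd\nu+2\int\na\chi^2\cdot\na f\dd\nu\ge-C\vartheta^2,
\]
because $\scal$ and $f$ are bounded below. With Lemma \ref{lem:w}, we get $0\le\int(1-\chi^2)(\Theta-w)\dd\nu\le C\vartheta^2$. Since $\vartheta(s_1)^2\le C\int_{s_1}^\infty\vartheta^2$, the lemma follows.
\end{proof}

\subsection*{Positive rank}

\begin{proof}[Proof of Theorem \ref{thm:loj}(i)]
Take $\Lambda=2s$. We have $\int(x_i^2-2)^2\dd\bar\nu=8$, and so $\int\dot U^2\dd\bar\nu=r/(2s^4)$. By \eqref{eq:Phifinal} and \eqref{eq:h},
\[
2\int\chi^2|\Phi|^2\dd\nu=\frac m2\int\dot U^2\dd\bar\nu+O(s^{-5+\ep})=\frac{mr}{4s^4}+O(s^{-5+\ep}).
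\]
Lemma \ref{lem:tail} now gives the expansions of both $D$ and $E$.
\end{proof}

\subsection*{Rank zero}

\begin{proof}[Proof of Theorem \ref{thm:loj}(ii)]
Fix a large $s_*$ and put $\delta:=D(s_*-\log2)$. Below, $o(1)$ tends to $0$ as $s_*\to\infty$.

\smallskip
\emph{Step 1: the region.} For $s\ge s_*$ we have $E(s)\le\delta$. For small $\eta>0$, Theorem \ref{thm:FL}(iii) gives
\begin{equation}\label{eq:region}
\NN\le\delta^{\eta/8}\quad\text{on }\Omega_{(1-2\eta)\log(1/\delta)}(s).
\end{equation}
The embedding $\varphi$ does describe the component containing $y_0$. Indeed, the images of a large fixed compact set under $\varphi$ and $\psi$ both have measure greater than $1/2$, so they meet.

Choose $\eta$ small relative to the constant $c$ in Proposition \ref{prop:ext}. For $s\ge s_*+1/10$, that proposition gives $\NN_l\le C\delta^{c'}$ on $\Omega_{(1+c/2)\log(1/\delta)}(s)$, with $c'>0$. Set $2s_2:=(1+c/3)\log(1/\delta)$. We claim that for $s\ge s_*+1/10$, on $\{\bar f\le\Lambda(s)\}$,
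\begin{equation}\label{eq:small}
[h]_2+|\Phi|\le C\Lambda^{-7/4}\xx^3=o(1),\qquad\NN_2=o(1).
\end{equation}
For $s\ge s_2$, this follows from Section \ref{sec:int}, since $r=0$. For $s<s_2$, integrate $\partial_sg=2\Phi$ and $\partial_sf=\Tr\Phi$ backward from $s_2$, as in Proposition \ref{prop:growth}. The additional error is at most $Cs_2\delta^{c'}$, which is much smaller than $s_2^{-7/4}$.

\smallskip
\emph{Step 2: the equation.} Put $T=\chi\Phi$, $S=(\partial_s-\bar\LL)T$ and $\Xi=\|\chi\na w\|$. Up to cutoff errors,
\[
S=(\LL-\bar\LL)T+2\Phi T+\chi\na^2w .
\]
The second-order coefficient of $\LL-\bar\LL$ is $O(|h|)$, and its derivative is $O([h]_1)$. The other coefficients are $O(\xx[h]_2)$. Also, $\na^2w-\bar\na^2w=O([h]_1|\na w|)$. Integrating by parts once and using \eqref{eq:gauss}, \eqref{eq:w} and \eqref{eq:small}, we obtain
\begin{equation}\label{eq:S1}
\|S\|_{H^{-1}}+\|\Div_{\bar f}T\|\le o(1)\|T\|_{H^1}+C\Xi+C\vartheta .
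\end{equation}
Let $T_0$ be the component of $T$ in $\KK_0g_S$. Tensors in this space have polynomial growth and are divergence-free. So the pairing of $\chi\bar\na^2w$ with them is a cutoff error, and the same integration by parts gives
\begin{equation}\label{eq:S2}
\|\dot T_0\|\le C\Lambda^{-7/4}(\|T\|_{H^1}+\Xi)+C\vartheta .
\end{equation}

\smallskip
\emph{Step 3: integration in time.} Let $s_1\in[s_*+1/10,s_*+\log2]$. The time integrals below are over $[s_1,\infty)$, and they are finite by Proposition \ref{prop:growth}. By \eqref{eq:w},
\[
\frac{\mathrm d}{\mathrm ds}\int\chi^2(w-\Theta)^2\dd\nu\ge\Xi^2-o(1)\|T\|^2-C\vartheta^2 .
\]
The integral on the left is nonnegative and tends to $0$. Hence
\[
\int\Xi^2\le o(1)\int\|T\|^2+C\int\vartheta^2 .
\]
Let $T_\pm$ be the components of $T$ in $\mathcal E_\pm$. The energy estimates, forward from $s_1$ for $T_-$ and backward from infinity for $T_+$, give
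\[
\int\big(\|T_-\|_{H^1}^2+\|T_+\|_{H^1}^2\big)\le C\|T(s_1)\|^2+C\int\|S\|_{H^{-1}}^2 .
\]
The $\mathcal G$-component is controlled by \eqref{eq:S1} and Lemma \ref{lem:spec}. For $T_0$, we use Hardy's inequality, \eqref{eq:S2} and $s-s_1\le\Lambda$:
\[
\int\|T_0\|^2\le4\int(s-s_1)^2\|\dot T_0\|^2\le o(1)\int\big(\|T\|_{H^1}^2+\Xi^2\big)+C\int\vartheta^2 .
\]
Adding these estimates and absorbing the $o(1)$ terms, we get
\[
\int\|T\|_{H^1}^2\le C\|T(s_1)\|^2+C\int\vartheta^2 .
\]
Here $\|T(s_1)\|^2\le CW'(s_1)$ and $\int\vartheta^2\le s_2^Ce^{-2s_2}=o(\delta)$. By Lemma \ref{lem:tail},
\[
D(s_1)\le CW'(s_1)+o(\delta).
\]
Averaging over $s_1$ gives $D(s_*+\log2)\le CE(s_*)+o(\delta)$. Since $\delta=D(s_*+\log2)+E(s_*)$, we conclude that
\begin{equation}\label{eq:one}
D(s_*)\le D(s_*-\log2)\le CE(s_*).
\end{equation}
This proves (ii). Since $E\to0$, parts (i) and (ii) imply the first assertion of Theorem \ref{thm:loj}.
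\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
By \eqref{eq:one}, we have $D(s+\log2)\le(1-1/C)D(s-\log2)$, so $D$ decays exponentially. The proof of \eqref{eq:region} applies to any small upper bound $\delta$ for $D(s_*-\log2)$. It gives $\NN\le e^{-\gamma's}$ on $\Omega_{\gamma's}(s)$ for some $\gamma'>0$.

Apply Corollary \ref{cor:iter} with $\lambda=e^{\gamma s}$, where $\gamma<1/2$ is small. We obtain $\NN_l\le Ce^{-\gamma s}$ on $\Omega_{e^{\gamma s}}(s)$. Integrating from infinity as in Proposition \ref{prop:growth} gives $[h]_l\le Ce^{-\gamma s}$ on $\{|x|\le e^{\gamma s/3}\}$. With \eqref{eq:det}, this proves the second assertion after renaming $\gamma$.

For the first assertion, take $\Lambda=2s$ and $T=\chi\Phi$. Suppose that $\|T\|\le Ce^{-\mu s}$ for some $\mu\in(0,\gamma_m]$, which is true for small $\mu$. Lemma \ref{lem:tail} gives $D\le Ce^{-2\mu s}$. By Lemma \ref{lem:w},
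\[
\|\chi(w-\Theta)\|^2\le Ce^{-\gamma s}D\le Ce^{-(2\mu+\gamma)s}.
\]
Interpolating by \eqref{eq:gauss} and using $[h]_2+|\Phi|\le Ce^{-\gamma s}$, we find
\[
\|\chi(w-\Theta)\|_{H^l}+\|(\partial_s-\bar\LL)T\|+\|\Div_{\bar f}T\|\le Ce^{-(\mu+\gamma/3)s}.
\]
Integrate the components in $\mathcal E_+$ and $\KK_0g_S$ from infinity, integrate the component in $\mathcal E_-$ forward, and bound the $\mathcal G$-component by the divergence. This improves $\mu$ to $\min\{\gamma_m,\mu+\gamma/4\}$. After finitely many steps, $\mu=\gamma_m$. Interior estimates for \eqref{eq:Phi} then give $[\Phi]_l=O(e^{-\gamma_ms})$ on compact sets. Integrating in time completes the proof.
\end{proof}

\section{Nondegenerate singularities}\label{sec:iso}

\begin{proof}[Proof of Corollary \ref{cor:iso}]
Let $\UU(s):=\xi_t(\Omega_s(s))$ with $t=-e^{-s}$. By \eqref{eq:basic}, at a point of $\overline{\UU(s)}$ that is fixed in the original gauge, we have
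\begin{equation}\label{eq:exit}
\frac{\mathrm d}{\mathrm ds}f_z=f_z+O(1).
\end{equation}
So $\overline{\UU(s')}\subset\UU(s)$ whenever $s'>s$ are large. Fix a large $s_1$, and put $\UU=\UU(s_1)$ and $\Sigma=\bigcap_{s\ge s_1}\overline{\UU(s)}$. By Theorem \ref{thm:main},
\[
\nu_{z;t}(\UU(s))\to1,\qquad\operatorname{diam}_{G(t)}\UU(s)\le C\sqrt{se^{-s}},\qquad|\Rm|\le C/|t|\ \text{ on }\UU(s).
\]
Each $y\in\UU\setminus\Sigma$ lies on $\partial\UU(s)$ for exactly one $s=s(y)$. This function is smooth by \eqref{eq:exit}, and it tends to infinity as $y\to\Sigma$.

At time $s(y)$ we have $|x|^2=4s+O(1)$. Since $r=k$, it follows that $U=2+o(1)$ on balls of any fixed radius around $y$. Rescale the flow by $e^{s(y)}$ and base it at $y$. As $s(y)\to\infty$, the time $-1$ slices converge smoothly to $g_E+2g_S$. The Ricci flow of this metric is $g_E+(1-t)g_S$, which has bounded geometry on $[-1,0]$.

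Pseudolocality, Shi's estimates and the uniqueness theorem of Chen--Zhu \cite{CZ} extend the convergence by a definite time step. Finitely many steps give smooth convergence to this flow, uniformly on $[-1,0)$. Hence, if $s_1$ is large, $|\Rm|\le Ce^{s(y)}\le C/|t|$ near $y$ for all $t\ge-e^{-s(y)}$. This proves (i) and the smooth convergence in (ii). It also gives
\begin{equation}\label{eq:Rfinal}
\scal(y,0)=\big(\tfrac m2+o(1)\big)e^{s(y)} .
\end{equation}

Differentiating $f_z(y,-e^{-s(y)})=s(y)$ and using \eqref{eq:exit}, we get $\mathrm ds=-(1+o(1))\,\mathrm df_z/s$. In the rescaled metric, $\mathrm df_z/\sqrt s$ converges to a unit covector of the Euclidean factor. Its length is constant along the limit flow. Therefore $|\mathrm ds|_{G(0)}=(1+o(1))e^{s/2}s^{-1/2}$.

Thus $\varrho:=2\sqrt s\,e^{-s/2}$ satisfies $|\mathrm d\varrho|_{G(0)}=1+o(1)$. Following its gradient lines gives $d=(1+o(1))\varrho$. It follows that $s=(2+o(1))|\log d|$ and $e^s=(8+o(1))|\log d|/d^2$. Substituting in \eqref{eq:Rfinal} completes the proof.
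\end{proof}

\end{document}
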